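\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}

\title[The critical set of harmonic maps into CAT(0) spaces]
{The measure and the structure of the critical set of harmonic maps into CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

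\begin{document}

\begin{abstract}
Starting from the point-dependent frequency estimates of Focardi and Spadaro \cite{FS2}, we study the points of order larger than one of a harmonic map from an $n$-dimensional Riemannian manifold into an arbitrary complete CAT(0) space. We prove:
\begin{itemize}
\item[(i)] local finiteness of the $(n-2)$-dimensional Minkowski content of the set of points of order at least $1+\eps$, with a bound independent of the target;
\item[(ii)] $(n-2)$-rectifiability of the set of all points of order larger than one;
\item[(iii)] $k$-rectifiability of its $k$-th stratum, for every $k$.
\end{itemize}
The target need not be locally compact, polyhedral or finite dimensional. As a consequence, the singular set of a harmonic map into any Euclidean building is $(n-2)$-rectifiable, which was known for locally finite buildings.
\end{abstract}

\maketitle

\section{Introduction}

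Superrigidity of lattices, representations of K\"ahler groups and their degenerations are among the subjects that lead to harmonic maps with values in singular spaces of nonpositive curvature \cite{GS,KS,BDM}. This paper deals with the general case. Let $(M,g)$ be a connected smooth Riemannian manifold of dimension $n\geq2$ and let $(X,d)$ be a complete CAT(0) space. A map $u:M\to X$ is \emph{harmonic} if it locally minimizes the Korevaar--Schoen energy $\int|\nabla u|^2$.

Such maps are locally Lipschitz. Following Gromov and Schoen \cite{GS}, a nonconstant harmonic map has at every point a finite \emph{order}
\[
\Ord^u(x):=\lim_{r\downarrow0}\frac{r\int_{B^g_r(x)}|\nabla u|^2}{\int_{\de B^g_r(x)}d^2(u,u(x))}\geq1,
\]
where $B^g_r(x)$ is the geodesic ball. We set
\[
\Sigma(u):=\{\Ord^u>1\},\qquad \Sigma_\eps(u):=\{\Ord^u\geq1+\eps\}.
\]
For $X=\R$ the set $\Sigma(u)$ is $\{\nabla u=0\}$, so we call it the \emph{critical set}. For a tree it contains the branching set of $u$. For a Euclidean building it governs, through an induction on the dimension, the \emph{singular set} $\Sing(u)$, formed by the points no neighbourhood of which is mapped into one apartment.

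Depending on the target, the following is known.
\begin{itemize}
\item[(i)] \emph{The real line.} Naber and Valtorta \cite{NV2} proved $(n-2)$-dimensional Minkowski bounds for critical sets of solutions of elliptic equations.
\item[(ii)] \emph{Locally finite complexes.} The singular set has codimension two for Euclidean buildings \cite{GS} and for DM-complexes \cite{DM}. Its rectifiability was proved by Alper \cite{Al} for the trees arising in optimal partitions, and by Dees \cite{De} for $F$-connected complexes, which include locally finite buildings. Breiner and Dees \cite{BD1} proved the rectifiability of the singular strata for the same class. Very recently Stoner and Sun \cite{SS} extended this to maps from Euclidean domains into locally finite DM-complexes.
\item[(iii)] \emph{Buildings that are not locally finite.} The singular set has Hausdorff codimension two, by Sun \cite{Su} for $\R$-trees and by Breiner, Dees and Mese \cite{BDM} in general. To our knowledge its rectifiability has remained open; compare the account in \cite{BD2}.
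\end{itemize}
We are not aware of any measure bound or rectifiability theorem for general CAT(0) targets. We show that no assumption on $X$ is needed.

To include the lower strata, work in a chart and write $|\nabla_Vu|^2$ for the energy density along a linear subspace $V\subset\R^n$. For $0\leq k\leq n-2$ let $\Sigma^k(u)$ be the set of $x\in\Sigma(u)$ such that
\begin{equation}\label{e:strata}
\liminf_{s\downarrow0}\ \min_{\dim V=k+1}\frac{\int_{B_s(x)}|\nabla_Vu|^2}{\int_{B_s(x)}|\nabla u|^2}>0 .
\end{equation}
This expresses through the energy the usual requirement that no blow-up at $x$ be invariant in $k+1$ directions. It does not depend on the chart (see Section~\ref{ss:proofs}). We denote by $\cT_r(E)$ the $r$-neighbourhood of a set $E$.

\begin{theorem}\label{t:main}
Let $u:M\to X$ be a nonconstant harmonic map into a complete CAT(0) space. Then:
\begin{itemize}
\item[(i)] for every $\eps>0$ and every compact $K\subset M$ there is $C>0$ such that
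\[
\vol_g\big(\cT_r(\Sigma_\eps(u)\cap K)\big)\leq C\,r^2\qquad\text{for all small }r>0;
\]
in particular $\Sigma_\eps(u)$ has locally finite $\cH^{n-2}$ measure;
\item[(ii)] $\Sigma(u)$ is countably $(n-2)$-rectifiable;
\item[(iii)] $\Sigma^{n-2}(u)=\Sigma(u)$, the set $\Sigma^0(u)$ is countable, and $\Sigma^k(u)$ is countably $k$-rectifiable for every $k$.
\end{itemize}
\end{theorem}

In a normalized chart, the constant in (i) depends only on $n$, $\eps$ and an upper bound for the frequency at unit scale. It does not depend on $X$ (Theorem~\ref{t:quant}). The exponent in (i) is attained by the function $x_1x_2$. The parameter $\eps$ appears because general targets have no order gap: the conformal parametrization of the flat cone of angle $2\pi(1+\eps)$ has order $1+\eps$ at the origin.

Together with the splitting theorem of \cite{BDM}, Theorem~\ref{t:main} settles the case of buildings, understood in the sense of \cite{KL}.

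\begin{theorem}\label{t:buildings}
Let $u:M\to X$ be a harmonic map into a Euclidean building, not necessarily locally finite. Then $\Sing(u)$ is countably $(n-2)$-rectifiable, and it is a countable union of sets of finite $(n-2)$-dimensional upper Minkowski content. If $X$ is one-dimensional, that is an $\R$-tree, then $\Sing(u)$ itself has locally finite $(n-2)$-dimensional upper Minkowski content.
\end{theorem}

We do not claim that $\cH^{n-2}$ is locally finite on $\Sing(u)$ in higher rank. Nor do we treat the singular points of order one in DM-complexes, for which we refer to \cite{SS}.

The proof rests on an idea that Focardi and Spadaro \cite{FS2} developed for the fractional obstacle problem. Their frequency at a point $x$ is that of the solution minus a function depending on $x$. They show that its oscillation in space is nevertheless bounded by its variation in the radius, which is what the method of Naber and Valtorta \cite{NV1} requires, in the form given to it in \cite{DMSV,FS1}. A general CAT(0) space has no vertex from which to measure distances, so our frequency is also defined differently at each point: we measure them from a barycentre $p(x,r)$ of $u$.

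In \cite{FS2} the corrections at two nearby points differ by a term which is a priori of lower order. Here two barycentres may a priori be as far apart as the oscillation of $u$, and there is no linear structure in which to subtract them. The main new step is Proposition~\ref{p:osc}, which bounds their distance by the radial variation of the frequency. The mechanism is the following. If $u$ is almost $\alpha$-homogeneous about a point, then a contraction of the domain by $1/m$ corresponds to a geodesic contraction of $X$ by $m^{-\alpha}$. Cutting a translation into $m$ equal steps therefore gains a factor $m^{1-\alpha}$, which is small when $\alpha\geq1+\eps$. No blow-up or compactness argument is used.

\section{Harmonic maps and their frequency}

\subsection{Preliminaries}

From now on $B_r(x)$ is an open Euclidean ball. Until Section~\ref{ss:proofs}, $g$ is a smooth metric on $B_4$ with $\|g_{ij}-\delta_{ij}\|_{C^4(B_4)}\leq\omega_0$, where $\omega_0=\omega_0(n)$ is small, and $u:(B_4,g)\to X$ is harmonic and nonconstant. Base points lie in $\overline B_1$ and radii in $(0,1]$. Integrals with no indicated measure refer to $\vol_g$.

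Put $\rho_x:=\dist_g(x,\cdot)$ and $Y_x:=\nabla(\rho_x^2/2)$. On $B_2(x)$ we have $0.99|z-x|\leq\rho_x(z)\leq1.01|z-x|$ and
\begin{equation}\label{e:metric}
\big|\rho_x(z)-|z-x|_{g(x)}\big|+|Y_x(z)-(z-x)|\leq C|z-x|^2,\qquad|\nabla Y_x-\mathrm{Id}|\leq C|z-x| .
\end{equation}

We use three standard properties of $X$ (see \cite[\S2.1]{KS} and \cite{St}).
\begin{itemize}
\item[(C1)] For $\lambda\in[0,1]$ let $c_{p,\lambda}(y)$ be the point of the geodesic $[p,y]$ at distance $\lambda d(p,y)$ from $p$. Then $c_{p,\lambda}$ is $\lambda$-Lipschitz and
\[
d^2(y',c_{p,\lambda}(y))\leq(1-\lambda)d^2(y',p)+\lambda d^2(y',y)-\lambda(1-\lambda)d^2(p,y).
\]
\item[(C2)] The function $d^2(\cdot,p)-d^2(\cdot,q)$ is $2d(p,q)$-Lipschitz. This is Reshetnyak's quadruple inequality.
\item[(C3)] A compactly supported probability measure $\nu$ on $X$ has a unique barycentre $b$, and
$\int d^2(\cdot,P)\,d\nu\geq\int d^2(\cdot,b)\,d\nu+d^2(P,b)$ for all $P\in X$.
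\end{itemize}

For $P\in X$ write $f_P:=d^2(u,P)$. The following facts on $u$ come from \cite[\S\S2--3]{GS} and \cite[\S2]{KS}; see also \cite{Ki} for (H1) and \cite[\S2]{BDM}.
\begin{itemize}
\item[(H1)] The map $u$ is locally Lipschitz. There is a measurable field $\pi$ of nonnegative symmetric bilinear forms such that $|\nabla u|^2=\operatorname{tr}_g\pi$ and, for a.e.\ $z$, $d(u(z+\xi),u(z))=\pi_z(\xi,\xi)^{1/2}+o(|\xi|)$.
\item[(H2)] $\Delta_gf_P\geq2|\nabla u|^2$ weakly, for every $P\in X$.
\item[(H3)] $\int\big(|\nabla u|^2\dv_g Z-2\langle\pi,\nabla Z\rangle\big)=0$ for every smooth compactly supported field $Z$.
\item[(H4)] The map $u$ is not constant on any ball.
\end{itemize}
We set $|\de_\xi u|:=\pi(\xi,\xi)^{1/2}$, and $|\nabla_Vu|^2:=\sum_i\pi(e_i,e_i)$ for a Euclidean orthonormal basis $(e_i)$ of $V$. By (H1), $|\de_\xi(F\circ u)|\leq\operatorname{Lip}(F)|\de_\xi u|$ a.e.\ for Lipschitz $F:X\to\R$. Hence, at almost every point, the quadratic form
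\begin{equation}\label{e:Q}
Q_P(\xi,a):=\pi(\xi,\xi)-a\,\de_\xi f_P+a^2f_P\geq\big(|\de_\xi u|-|a|\sqrt{f_P}\big)^2
\end{equation}
is nonnegative on $\R^n\times\R$. It replaces the expression $|\de_\xi u-a(u-P)|^2$ of the linear theory.

\subsection{A frequency centred at barycentres}

Fix a smooth $\phi:[0,\infty)\to[0,1]$ with $\phi=1$ on $[0,\frac12]$, $\phi'<0$ on $(\frac12,1)$ and $\phi=0$ on $[1,\infty)$. As in \cite{DMSV,FS2} we use mollified quantities. With $\psi_{x,r}:=-\phi'(\rho_x/r)/\rho_x$, set
\begin{gather*}
D(x,r):=\int\phi(\rho_x/r)|\nabla u|^2,\qquad H_P(x,r):=\int\psi_{x,r}f_P,\\
I_P(x,r):=\frac{rD(x,r)}{H_P(x,r)},\qquad\Theta(x,r):=\big(r^{2-n}D(x,r)\big)^{1/2}.
\end{gather*}
Note that
\begin{equation}\label{e:balls}
\int_{B_{r/4}(x)}|\nabla u|^2\leq D(x,r)\leq\int_{B_{2r}(x)}|\nabla u|^2 .
\end{equation}

\begin{lemma}\label{l:mono}
We have $H_P>0$. There is $C_0=C_0(n)$ such that $N_P(x,r):=e^{C_0r}I_P(x,r)$ satisfies
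\begin{equation}\label{e:mono}
r\,\de_rN_P\geq\frac2{H_P}\int\psi_{x,r}\,Q_P(Y_x,I_P)\geq0 .
\end{equation}
Moreover, with $C=C(n)$,
\begin{equation}\label{e:growth}
I_P-Cr\leq r\,\de_r\log\Theta\leq I_P+r\,\de_r\log I_P+Cr .
\end{equation}
\end{lemma}

\begin{proof}
We drop the indices and set $G:=\frac1{2r}\int\psi\,\de_Yf$ and $E:=r^{-2}\int\psi\,\pi(Y,Y)$. Testing (H2) with $\phi(\rho/r)$ gives $G\geq D$, and the Cauchy--Schwarz inequality gives $G^2\leq EH$. Since $D>0$ by (H4), we get $H>0$.

Integrate by parts using $r\de_r\psi=-\de_Y\psi-\psi$, and apply (H3) with $Z=\phi(\rho/r)Y$. By \eqref{e:metric},
\[
r\de_rH=(n-1+O(r))H+2rG,\qquad r\de_rD=(n-2+O(r))D+2rE .
\]
Put $J:=rG/H$ and $K:=rE/D$. Then
\[
r\de_r\log I=2(K-J)+O(r),\qquad r\de_r\log\Theta=K+O(r).
\]
We have $I\leq J$ and $K\geq J^2/I\geq2J-I$. Hence $K-J\geq J-I\geq0$, and so $I\leq K\leq I+2(K-J)$. This proves \eqref{e:growth}. Finally,
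\[
\frac1H\int\psi\,Q(Y,I)=I(K-2J+I)\leq I(K-J),
\]
which gives \eqref{e:mono}.
\end{proof}

Let $p(x,r)$ be the barycentre of $u$ with respect to the normalized measure $\psi_{x,r}\vol_g$. It minimizes $P\mapsto H_P(x,r)$; this choice of centre goes back to \cite[\S2]{GS}. Our \emph{frequency} is
\[
N(x,r):=N_{p(x,r)}(x,r)=\max_{P\in X}N_P(x,r).
\]
It is continuous in $x$. As a supremum of nondecreasing functions, it is nondecreasing in $r$. By the coarea formula, if $a<\Ord^u(x)$ then $aH_{u(x)}(x,r)\leq rD(x,r)$ for small $r$. Therefore
\begin{equation}\label{e:ord}
N(x,r)\geq\Ord^u(x)\qquad\text{for all }r\in(0,1].
\end{equation}

We fix $\eps\in(0,1)$ and $\Lambda\geq1$ with
\begin{equation}\label{e:Lambda}
N(x,1)\leq\Lambda\qquad\text{for all }x\in\overline B_1 .
\end{equation}
The constants $c,C$ depend only on $n,\eps,\Lambda$. Further dependences are shown by subscripts.

\begin{lemma}\label{l:doubling}
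If $N(x,s)\geq1$ and $s\leq r\leq1$, then
\begin{equation}\label{e:doubling}
c\,(r/s)^{N(x,s)}\leq\frac{\Theta(x,r)}{\Theta(x,s)}\leq C\,(r/s)^\Lambda .
\end{equation}
If also $8r\leq1$ and $|y-x|\leq2r$, then $\Theta(y,r)\leq C\Theta(x,r)$.
\end{lemma}

\begin{proof}
The first inequality in \eqref{e:growth}, at radius $t\geq s$ and with $P=p(x,t)$, gives $t\de_t\log\Theta\geq N(x,s)-Ct$. Integration yields the lower bound. For the upper bound integrate the second inequality with $P=p(x,s)$, for which $c\leq I_P\leq\Lambda$ on $[s,1]$. The last claim follows from $D(y,r)\leq D(x,8r)$.
\end{proof}

\subsection{Almost homogeneity}

\begin{lemma}\label{l:homog}
Let $L\geq1$, $0<t\leq r\leq1/(8L)$ and $N(x,t)\geq1$. Set
\[
p:=p(x,t),\qquad\alpha:=N(x,t),\qquad W:=N(x,4Lr)-N(x,t)+r .
\]
Then
\begin{gather}
\int_{B_{Lr}(x)\setminus B_t(x)}\big(Q_p(z-x,\alpha)+Wf_p\big)\,dz\leq C_L\,W\,\Theta(x,r)^2r^n,\label{e:homog}\\
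d^2(p,p(x,s))\leq C_L\,W\,\Theta(x,r)^2\qquad\text{for all }s\in[t,4Lr].\label{e:bary}
\end{gather}
\end{lemma}

\begin{proof}
Write $\Theta:=\Theta(x,r)$ and let $s\in[t,4Lr]$. By monotonicity,
\[
\alpha=N_p(x,t)\leq N_p(x,s)\leq N(x,s)\leq\alpha+W .
\]
Thus $|I_p(x,s)-\alpha|\leq C_LW$. By Lemma~\ref{l:doubling} we also have $H_p(x,s)\leq C_Ls^{n-1}\Theta^2$.

Since $Q_p$ is a nonnegative quadratic form, \eqref{e:metric} gives on the support of $\psi_{x,s}$
\[
Q_p(z-x,\alpha)+Wf_p\leq2Q_p(Y_x,I_p(x,s))+Cs^4|\nabla u|^2+C_LWf_p .
\]
Multiply by $\psi_{x,s}$ and integrate in $z$ and in $s\in[t,4Lr]$. On the left, $\int_t^{4Lr}\psi_{x,s}\,ds\geq c$ on $B_{Lr}(x)\setminus B_t(x)$. On the right, the first term contributes at most $\int sH_p\,\de_sN_p\,ds\leq C_LW\Theta^2r^n$, by \eqref{e:mono}. The second contributes at most $C_Lr^4D(x,8Lr)\leq C_Lr^{n+2}\Theta^2$, and the third at most $C_LW\Theta^2r^n$. As $r^2\leq W$, this proves \eqref{e:homog}.

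Next, $H_p(x,s)/H_{p(x,s)}(x,s)=N(x,s)/N_p(x,s)\leq1+W$. Hence (C3) gives $c\,s^{n-1}d^2(p,p(x,s))\leq WH_p(x,s)$, and \eqref{e:bary} follows.
\end{proof}

\section{Main estimates on the frequency}

\subsection{A stability lemma for curves}

The next lemma turns the differential information in \eqref{e:homog} into a statement on distances.

\begin{lemma}\label{l:curve}
Let $\gamma:[0,T]\to X$ be Lipschitz, $p\in X$, $\alpha\geq1$ and $a:=d(\gamma,p)$. Put
\[
\eta^2:=\int_0^T\big(|\gamma'|^2+2\alpha aa'+\alpha^2a^2\big)\,ds,\qquad\lambda:=e^{-\alpha T}.
\]
Then $d\big(\gamma(T),c_{p,\lambda}(\gamma(0))\big)\leq C_T\,\eta$.
\end{lemma}

\begin{proof}
The integrand equals $(|\gamma'|-\alpha a)^2+2\alpha a(|\gamma'|+a')$. Since $|a'|\leq|\gamma'|$, both terms are nonnegative, and their sum is at least $(a'+\alpha a)^2$. With $a_0:=a(0)$ and $a_1:=a(T)$ we deduce
\[
|a(s)-e^{-\alpha s}a_0|\leq\sqrt T\,\eta\qquad\text{on }[0,T].
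\]
If $\lambda a_0\leq2\sqrt T\eta$, the distance to be estimated is at most $a_1+\lambda a_0\leq5\sqrt T\eta$. Otherwise $a\geq\lambda a_0/2$ on $[0,T]$, and so
\[
\ell:=\int_0^T(|\gamma'|+a')\,ds\leq\frac{\eta^2}{\lambda a_0}\leq\frac{\eta}{2\sqrt T}.
\]
Since $d(\gamma(0),\gamma(T))\leq a_0-a_1+\ell$, (C1) bounds the squared distance by
\[
(1-\lambda)a_1^2+\lambda(a_0-a_1+\ell)^2-\lambda(1-\lambda)a_0^2
=(a_1-\lambda a_0)^2+2\lambda(a_0-a_1)\ell+\lambda\ell^2 .
\]
This is at most $\big(T+2+\frac1{4T}\big)\eta^2$.
\end{proof}

\subsection{Oscillation of the frequency and of the barycentres}

We come to the central estimate. It plays the role of the oscillation estimate in \cite[\S4]{FS2}.

\begin{proposition}\label{p:osc}
For every $L\geq1$ there is $A=A(n,\eps,\Lambda,L)$ with the following property. Let $0<t\leq r\leq1/A$, $|x_1-x_2|\leq2r$ and $\alpha_i:=N(x_i,t)\geq1+\eps$ for $i=1,2$. Set
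\[
p_i:=p(x_i,t),\qquad W:=\sum_{i=1}^2\big(N(x_i,Ar)-N(x_i,t)\big)+r,
\]
and $\Omega:=B_{Lr}(x_1)\setminus(B_t(x_1)\cup B_t(x_2))$. Then
\begin{equation}\label{e:osc}
|\alpha_1-\alpha_2|^2+\frac1{\Theta(x_1,r)^2}\Big(d^2(p_1,p_2)+\frac1{r^n}\int_\Omega|\de_{x_2-x_1}u|^2\,dz\Big)\leq C_L\,W .
\end{equation}
\end{proposition}

\begin{proof}
An integer $m=m(n,\eps,\Lambda)\geq2$ will be chosen in Step 4, and we take $A:=8(L+150m+2)$. Translate and dilate the domain, and multiply $d$ by a constant, so that $x_1=0$, $r=1$ and $\Theta(0,1)=1$. The first derivatives of the metric are now $O(\sigma)$, where $\sigma\leq W$ is the original radius. Put
\[
v:=x_2,\quad w:=\sqrt W,\quad\sd:=d(p_1,p_2),\quad\sa:=\alpha_1-\alpha_2,\quad f_i:=f_{p_i},\quad Q_i:=Q_{p_i}(z-x_i,\alpha_i).
\]
Then $|v|\leq2$ and $\sigma\leq Cw$. By Lemmas~\ref{l:doubling} and~\ref{l:homog}, for $1\leq R\leq L+150m$,
\begin{equation}\label{e:small}
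\int_{B_R\setminus(B_t(x_1)\cup B_t(x_2))}(Q_1+Q_2+w^2f_1)\,dz\leq C_R\,w^2 .
\end{equation}
Constants denoted by $C$ are independent of $R$ and $m$ until $m$ is fixed.

\smallskip\noindent\textbf{1.}
Apply the Cauchy--Schwarz inequality for the form $Q_{p_i}$, pairing $(z-x_i,\alpha_i)$ first with $(v,0)$ and then with $(0,1)$. With $T_i:=(z-x_i)\cdot\nabla-2\alpha_i$, we find
\begin{equation}\label{e:CS}
\Big|\pi(v,z-x_i)-\frac{\alpha_i}2\de_vf_i\Big|\leq|\de_vu|\sqrt{Q_i},\qquad|T_if_i|\leq2\sqrt{f_iQ_i}.
\end{equation}
Now $\pi(v,v)=\pi(v,z-x_1)-\pi(v,z-x_2)$ and $\alpha_1f_1-\alpha_2f_2=\sa f_1+\alpha_2(f_1-f_2)$. By (C2), $|\de_v(f_1-f_2)|\leq2\sd|\de_vu|$. Hence, almost everywhere,
\begin{equation}\label{e:pointwise}
|\de_vu|\leq\sqrt{Q_1}+\sqrt{Q_2}+|\sa|\sqrt{f_1}+\Lambda\sd .
\end{equation}

\smallskip\noindent\textbf{2.}
We estimate $\sa$ in terms of $\sd$. Since $T_1-T_2=\de_v-2\sa$ and $T_1T_2-T_2T_1=\de_v$, we have $2\sa=(T_1+1)T_2-(T_2+1)T_1$. Thus, in the sense of distributions,
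\begin{equation}\label{e:comm}
2\sa f_1=(T_1+1)T_2f_2-(T_2+1)T_1f_1+(T_1+1)T_2(f_1-f_2).
\end{equation}
For $30\leq R\leq30m$ let $\cA_R:=\{R<|z|<4R\}$ and $\chi_R:=\chi(|z|/R)^4$. Here $\chi\geq0$ is a fixed smooth function, equal to $1$ on $[1,4]$ and supported in $[\frac12,5]$. Put $h_R^2:=R^{-n}\int\chi_Rf_1\,dz$.

We have $R^j|\nabla^j\chi_R|\leq C\chi_R^{1/2}$ for $j\leq2$. Therefore $(T_i^*+1)\chi_R$ and $T_2^*(T_1^*+1)\chi_R$ are bounded by $C\chi_R^{1/2}$, where $T_i^*$ is the formal adjoint. Moreover
\[
\sqrt{f_2}\leq\sqrt{f_1}+\sd,\qquad|f_1-f_2|\leq\sd\,(2\sqrt{f_1}+\sd).
\]
Testing \eqref{e:comm} with $\chi_R$ and using \eqref{e:small} and \eqref{e:CS}, we obtain
\[
|\sa|h_R^2\leq(h_R+\sd)(C\sd+C_Rw).
\]
If $h_R\geq\sd$ we divide by $h_R$. If $h_R<\sd$ we use $|\sa|\leq\Lambda$. In both cases
\begin{equation}\label{e:a}
|\sa|h_R\leq C\sd+C_Rw .
\end{equation}
Inserting this in \eqref{e:pointwise} gives
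\begin{equation}\label{e:large}
R^{-n}\int_{\cA_R}|\de_vu|\,dz\leq C\sd+C_Rw .
\end{equation}
It is essential that the coefficient of $\sd$ does not depend on $R$.

\smallskip\noindent\textbf{3.}
We estimate $\sd$ in terms of a translation. Let $q_i:=p(x_i,100)$. This is the barycentre of $u(x_i+\cdot)$ with respect to the probability measure $\nu_i$ with density proportional to $(\psi_{x_i,100}\sqrt{\det g})(x_i+\cdot)$. The two densities are bounded by $C$ and supported in $U_0:=\{45\leq|z|\leq110\}$. By \eqref{e:metric} they differ by at most $C\sigma$.

Let $F:=d^2(\cdot,q_2)-d^2(\cdot,q_1)$. Applying (C3) twice and then (C2),
\begin{align*}
2d^2(q_1,q_2)&\leq\int F(u(z))\,d\nu_1-\int F(u(z+v))\,d\nu_2\\
&=\int\big(F(u(z))-F(u(z+v))\big)d\nu_1+\int\big(F(u(z+v))-F(p_1)\big)\,d(\nu_1-\nu_2)\\
&\leq C\,d(q_1,q_2)\Big(\int_{U_0}d(u(z),u(z+v))\,dz+\sigma\Big).
\end{align*}
In the last line we used $\int_{\cA_{30}}f_1\,dz\leq C$, which is part of \eqref{e:small}. By \eqref{e:bary}, $d(p_i,q_i)\leq Cw$. Dividing the translation by $v$ into $m$ equal steps, we arrive at
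\begin{equation}\label{e:steps}
\sd\leq Cm\int_{U_1}d\big(u(z),u(z+v/m)\big)\,dz+Cw,\qquad U_1:=\{43\leq|z|\leq112\}.
\end{equation}

\smallskip\noindent\textbf{4.}
Let $\Phi:=c_{p_1,m^{-\alpha_1}}$ and $U_2:=\{41\leq|z|\leq114\}$. For a.e.\ $z\in U_2$ apply Lemma~\ref{l:curve} to $\gamma(s):=u(e^{-s}mz)$, with $T=\log m$, $p=p_1$ and $\alpha=\alpha_1$. By (H1) and Fubini's theorem, the integrand in that lemma is $Q_1(e^{-s}mz)$. Hence \eqref{e:small} gives
\[
\int_{U_2}d\big(u(z),\Phi(u(mz))\big)\,dz\leq C_mw .
\]
We use this at $z$ and at $z+v/m$. Since $\Phi$ is $m^{-\alpha_1}$-Lipschitz,
\begin{align*}
\int_{U_1}d\big(u(z),u(z+v/m)\big)\,dz&\leq m^{-\alpha_1}\int_{U_1}d\big(u(mz),u(mz+v)\big)\,dz+C_mw\\
&\leq m^{-\alpha_1}m^{-n}\int_{\cA_{30m}}|\de_vu|\,dz+C_mw\leq Cm^{-\alpha_1}\sd+C_mw .
\end{align*}
The last inequality is \eqref{e:large}. With \eqref{e:steps} and $\alpha_1\geq1+\eps$ we get
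\[
\sd\leq Cm^{-\eps}\sd+C_mw .
\]
We fix $m$ so that $Cm^{-\eps}\leq\frac12$, and conclude that $\sd\leq Cw$.

Finally, $h_{30}^2\geq c\,H_{p_1}(0,100)\geq c\,D(0,100)/\Lambda\geq c$. Thus \eqref{e:a} yields $|\sa|\leq Cw$. The bound on $\de_vu$ now follows from \eqref{e:pointwise} and \eqref{e:small}.
\end{proof}

\subsection{Nondegeneracy}

For $0\leq k\leq n-2$ and $0<r\leq\frac14$, let $\cS^k_{\eps,r}$ be the set of $x\in\overline B_1$ such that $N(x,r)\geq1+\eps$ and
\begin{equation}\label{e:qstrata}
\int_{B_s(x)}|\nabla_Vu|^2\geq\eps\int_{B_s(x)}|\nabla u|^2\qquad\text{whenever }s\in[r,\tfrac14]\text{ and }\dim V=k+1 .
\end{equation}
Put $\cS^k_\eps:=\bigcap_{r>0}\cS^k_{\eps,r}$. All these sets are closed. For $k=n-2$ the condition \eqref{e:qstrata} is automatic, in the following sense.

\begin{lemma}\label{l:nondeg}
There are $s_0\in(0,\frac14]$ and $\eps'\in(0,\eps]$, depending on $n,\eps,\Lambda$, such that
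\[
\{x\in\overline B_1:N(x,r)\geq1+\eps\}\subset\cS^{n-2}_{\eps',2r}\qquad\text{for }r\leq s_0/2 .
\]
\end{lemma}

\begin{proof}
Let $N(x,r)\geq1+\eps$ and $s\in[2r,s_0]$, and let $V$ be a hyperplane. Write
\[
\mathcal E:=\int_{B_s(x)}|\nabla u|^2,\qquad\kappa^2\mathcal E:=\int_{B_s(x)}|\nabla_Vu|^2,\qquad t:=s/2 .
\]
Choose $g(x)$-orthonormal affine coordinates $(z',z_n)$ centred at $x$, with $V=\{z_n=0\}$. In $B_s(x)$ we have
\[
\pi_{ij}=|\nabla u|^2\delta_{in}\delta_{jn}+O\big(|\nabla_Vu||\nabla u|+s|\nabla u|^2\big).
\]
Let $\phi_t:=\phi(\rho_x/t)$ and $Z:=\phi_t\,(z',-z_n)$. For the Euclidean divergence, $\dv Z-2\de_nZ^n=\dv(\phi_tz)$. Hence (H3) gives
\[
\Big|\int|\nabla u|^2\dv(\phi_tz)\Big|\leq C(\kappa+s)\mathcal E .
\]
By \eqref{e:metric}, the integral equals $nD(x,t)-t\de_tD(x,t)+O(s)\mathcal E$. On the other hand, if $s_0$ is small, \eqref{e:growth} and Lemma~\ref{l:doubling} give
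\[
t\de_tD-nD=2D\,(t\de_t\log\Theta-1)\geq\eps D\geq c\,\mathcal E .
\]
So $\kappa\geq c$, provided $s_0$ is small enough. For $s\in[s_0,\frac14]$ we use this bound at radius $s_0$, together with \eqref{e:balls} and \eqref{e:doubling}.
\end{proof}

\section{Proofs of the main results}

In Sections~\ref{ss:flat}--\ref{ss:cover} we fix $k$ and $r_0\in(0,\frac14]$, and write $\cS:=\cS^k_{\eps,r_0}$. No constant depends on $r_0$.

\subsection{Mean-flatness}\label{ss:flat}

For a finite measure $\mu$ on $\R^n$, the Jones numbers are
\[
\beta_\mu^2(x,r):=\inf_{\mathcal L}\ r^{-k-2}\int_{B_r(x)}\dist^2(y,\mathcal L)\,d\mu(y),
\]
where $\mathcal L$ ranges over the affine $k$-planes.

\begin{proposition}\label{p:beta}
There is $A_1=A_1(n,\eps,\Lambda)$ with the following property. Set $W(y,r):=N(y,A_1r)-N(y,r)+r$. If $\mu$ is supported in $\cS$, $x\in\cS$ and $r_0\leq r\leq1/A_1$, then
\[
\beta_\mu^2(x,r)\leq Cr^{-k}\int_{B_r(x)}W(y,r)\,d\mu(y).
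\]
\end{proposition}

\begin{proof}
By \eqref{e:balls} and \eqref{e:doubling}, for $16\leq R\leq1/(4r)$ the energy in $B_{2r}(x)$ is at most $CR^{-n}$ times the energy in $B_{Rr}(x)$. Fix $R=R(n,\eps,\Lambda)$ large, require $A_1\geq4R$, and put $U:=B_{Rr}(x)\setminus B_{2r}(x)$. Then \eqref{e:qstrata} gives
\begin{equation}\label{e:lower}
\int_U|\nabla_Vu|^2\geq\frac\eps2\int_{B_{Rr}(x)}|\nabla u|^2\geq c\,r^{n-2}\Theta(x,r)^2\qquad\text{if }\dim V=k+1 .
\end{equation}
Consider the bilinear form $\Pi:=\int_U\pi$. For $A_1$ large, Proposition~\ref{p:osc} with $t=r$ and $L=R+1$, and Lemma~\ref{l:doubling}, give
\begin{equation}\label{e:upper}
\Pi(y-y',y-y')\leq Cr^n\Theta(x,r)^2\big(W(y,r)+W(y',r)\big)\qquad\text{for }y,y'\in\cS\cap B_r(x).
\end{equation}

Assume $\mu(B_r(x))>0$ and let $\bar y$ be the centre of mass of $\mu$ in $B_r(x)$. Let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $\int_{B_r(x)}(y-\bar y)\otimes(y-\bar y)\,d\mu$, with orthonormal eigenvectors $e_j$. Then $\beta^2_\mu(x,r)\leq nr^{-k-2}\lambda_{k+1}$. Moreover, with $V:=\operatorname{span}(e_1,\dots,e_{k+1})$,
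\[
\iint_{B_r(x)^2}\Pi(y-y',y-y')\,d\mu\,d\mu=2\mu(B_r(x))\sum_j\lambda_j\Pi(e_j,e_j)\geq2\mu(B_r(x))\,\lambda_{k+1}\int_U|\nabla_Vu|^2 .
\]
By \eqref{e:lower} and \eqref{e:upper}, $\lambda_{k+1}\leq Cr^2\int_{B_r(x)}W(y,r)\,d\mu(y)$.
\end{proof}

\subsection{Rigidity}

If the frequency is almost constant at $k+1$ well spread points, then it cannot drop much at nearby points of $\cS$.

\begin{proposition}\label{p:rigid}
For $\tau,\eta\in(0,1)$ there are $0<\delta\leq\min\{\tau,\eta,\frac1{20}\}$ and $A_2\geq1$, depending on $n,\eps,\Lambda,\tau,\eta$, with the following property. Let $r_0/\delta\leq r\leq1/A_2$, $y\in\cS$ and $x_0,\dots,x_k\in\cS\cap B_r(y)$. Assume that
\[
\dist\big(x_i,\operatorname{aff}(x_0,\dots,x_{i-1})\big)\geq\tau r\quad(i\geq1),\qquad N(x_i,A_2r)-N(x_i,\delta r)\leq\delta\quad(i\geq0).
\]
Then $N(y,r/20)\geq N(x_0,r/20)-\eta$.
\end{proposition}

\begin{proof}
Let $A_2$ be at least $1/\delta$ and at least the constant of Proposition~\ref{p:osc} for $L=10$. Normalize as before, so that $x_0=0$, $r=1$ and $\Theta(0,1)=1$. The first derivatives of the metric are then $O(\delta)$, and $\int_{B_{10}}|\nabla u|^2\leq C$. Put
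\[
V:=\operatorname{span}(x_1,\dots,x_k),\qquad\alpha:=N(0,\delta),\qquad f:=f_{p(0,\delta)},\qquad Q:=Q_{p(0,\delta)}(z,\alpha).
\]
By Lemma~\ref{l:doubling}, the energy in each ball $B_\delta(x_i)$ is at most $C\delta^n$. Proposition~\ref{p:osc} and Lemma~\ref{l:homog}, with $t=\delta$, therefore give
\begin{equation}\label{e:inv}
\int_{B_{10}}|\nabla_Vu|^2\leq C_\tau\delta,\qquad\int_{B_{10}\setminus B_\delta}Q\leq C\delta .
\end{equation}

\smallskip\noindent\textbf{1.}
We claim that, given $\gamma\in(0,1)$, we have $\dist(y,V)\leq\gamma$ if $\delta$ is small enough. Suppose not. Let $\theta<\frac12$, $s<\gamma/2$ and $\delta\leq\theta s$, so that $B_s(y)\subset B_{10}\setminus B_\delta$. Denote by $\|\cdot\|_s$ the $L^2$ average on $B_s(y)$, and set $\kappa(s):=\Theta(y,s)/s$. By \eqref{e:balls} and Lemma~\ref{l:doubling},
\[
c\,s^\Lambda\leq c\,\kappa(s)\leq\|\nabla u\|_s\leq C\kappa(s),\qquad\|\nabla u\|_{\theta s}\leq C\theta^\eps\kappa(s).
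\]
By \eqref{e:Q}, the radial derivative satisfies $\big||\de_zu|-\alpha\sqrt f\big|\leq\sqrt Q$. Hence $\|\sqrt f\|_{\theta s}\leq C\theta^\eps\kappa(s)+C_{\theta,s}\sqrt\delta$. The Poincar\'e inequality for $\sqrt f$ then gives
\[
\|\sqrt f\|_s\leq(C\theta^\eps+C_\theta s)\,\kappa(s)+C_{\theta,s}\sqrt\delta .
\]
In $B_s(y)$, the derivative along the constant vector $y$ satisfies
\[
|\de_yu|\leq|\de_zu|+Cs|\nabla u|\leq\alpha\sqrt f+\sqrt Q+Cs|\nabla u| .
\]
Let $V':=V\oplus\R y$. Since $\dist(y,V)>\gamma$, we deduce with \eqref{e:inv} that
\[
\|\nabla_{V'}u\|_s\leq\gamma^{-1}\Big((C\theta^\eps+C_\theta s)\,\kappa(s)+C_{\theta,s,\tau}\sqrt\delta\Big).
\]
Choose $\theta$, then $s$, then $\delta$ small. The right-hand side becomes less than $\sqrt\eps\,\|\nabla u\|_s$, which contradicts \eqref{e:qstrata} at $y$.

\smallskip\noindent\textbf{2.}
By Step 1 and \eqref{e:inv},
\[
\zeta:=\Big(\int_{B_{10}}|\de_yu|^2\Big)^{1/2}+\delta\leq C\gamma+C_\tau\sqrt\delta .
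\]
Put $s_1:=\frac1{20}$ and $\chi_t:=\phi(\rho_0(\cdot-ty)/s_1)$ for $t\in[0,1]$. By (H3) with $Z=\chi_t\,y$ we have $\big|\frac d{dt}\int\chi_t|\nabla u|^2\big|\leq C\zeta$. By \eqref{e:metric}, $\chi_1=\phi(\rho_y/s_1)+O(\delta)$. Thus
\[
|D(y,s_1)-D(0,s_1)|\leq C\zeta .
\]

Let $P$ be $p(0,s_1)$ or $p(y,s_1)$. At its own centre $H_P$ is at most $C$, because the frequency is at least $1$. So $\int_{B_2}f_P\leq C$ by the Poincar\'e inequality. Translating the weight in the same way, we get
\[
|H_P(y,s_1)-H_P(0,s_1)|\leq C\int_{B_2}\big(|\de_yf_P|+\delta f_P\big)\leq C\zeta .
\]
Hence $\min_PH_P(y,s_1)$ and $\min_PH_P(0,s_1)$ differ by at most $C\zeta$. Both are at least $c$, by \eqref{e:Lambda} and Lemma~\ref{l:doubling}. It follows that $|N(y,s_1)-N(0,s_1)|\leq C\zeta$. This is at most $\eta$ if we choose first $\gamma$ and then $\delta$ small.
\end{proof}

\subsection{Packing and covering}\label{ss:cover}

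This part follows the scheme of \cite{NV1}, as presented in \cite{DMSV,FS1}. We use two known results, for $k\geq1$.
\begin{itemize}
\item[(R1)] \cite[Theorem~3.4, Remark~3.9]{NV1}. There are $\delta_R,C_R>0$, depending only on $n$, with the following property. Let $B_{s_j}(y_j)$ be disjoint balls with $y_j\in B_t(z)$ and $s_j\leq t$, and let $\mu:=\sum_js_j^k\delta_{y_j}$. If
\[
\int_{B_b(z')}\int_0^b\beta_\mu^2(y,s)\frac{ds}s\,d\mu(y)\leq\delta_Rb^k\qquad\text{for all }B_b(z')\subset B_{2t}(z),
\]
then $\mu(B_t(z))\leq C_Rt^k$.
\item[(R2)] \cite{AT}. Let $E$ be a Borel set with $\cH^k(E)<\infty$, and let $\mu$ be the restriction of $\cH^k$ to $E$. If $\int_0^1\beta^2_\mu(y,s)\frac{ds}s<\infty$ for $\mu$-a.e.\ $y$, then $E$ is countably $k$-rectifiable.
\end{itemize}
We shall also use that, by monotonicity,
\begin{equation}\label{e:tele}
\int_a^bW(y,s)\frac{ds}s\leq\big(N(y,A_1b)-N(y,a)\big)\log A_1+b .
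\end{equation}

\begin{lemma}\label{l:pack}
There is $\eta_0=\eta_0(n,\eps,\Lambda)\in(0,1/(4A_1)]$ with the following property. Let $\varrho\leq\eta_0$, and let $B_{s_j}(y_j)$ be finitely many disjoint balls with
\[
y_j\in\cS\cap B_\varrho(x),\qquad2r_0\leq s_j\leq\varrho,\qquad N(y_j,4A_1\varrho)-N(y_j,s_j/2)\leq\eta_0 .
\]
Then $\sum_js_j^k\leq C(n)\varrho^k$.
\end{lemma}

\begin{proof}
Let $k=0$ and suppose that there are two centres $y,y'$. Proposition~\ref{p:beta}, with $\mu=\delta_y+\delta_{y'}$ and $r=2|y-y'|$, gives $\frac18\leq C\eta_0$. This is false for small $\eta_0$.

Let $k\geq1$ and $\mu_t:=\sum_{s_j\leq t}s_j^k\delta_{y_j}$. We prove that
\begin{equation}\label{e:ind}
\mu_t(B_t(z))\leq C_Rt^k\qquad\text{for all }z\in\R^n
\end{equation}
and all $t\leq\varrho$. This is trivial for $t<\min_js_j$. It therefore suffices to prove it at radius $t$, assuming it at all radii up to $t/2$.

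For $b\leq4t$, a ball of radius $b$ is covered by $C(n)$ balls of radius $t/2$. By disjointness, it contains at most $C(n)$ centres with $t/2<s_j\leq b$. The inductive assumption thus gives
\begin{equation}\label{e:rough}
\mu_b(B_b(z'))\leq C(n)b^k\qquad\text{for all }b\leq4t\text{ and }z'\in\R^n .
\end{equation}

Let $\mu$ be the restriction of $\mu_t$ to $B_t(z)$, and let $b\leq2t$. If $y\in\operatorname{spt}\mu$ and $\beta_\mu(y,s)\neq0$, then $B_s(y)$ contains at least two centres. All the centres in it then have $s_j\leq2s$, and in particular $s\geq r_0$. Proposition~\ref{p:beta} and Fubini's theorem give
\[
\int_{B_b(z')}\int_0^b\beta_\mu^2(y,s)\frac{ds}s\,d\mu(y)\leq C\sum_{\substack{y_j\in B_{2b}(z')\\ s_j\leq2b}}s_j^k\int_{s_j/2}^b\frac{\mu(B_s(y_j))}{s^k}\,W(y_j,s)\frac{ds}s .
\]
For $s\geq s_j/2$, disjointness gives $\mu(B_s(y_j))\leq\mu_{2s}(B_{2s}(y_j))$. By \eqref{e:rough} and \eqref{e:tele}, the right-hand side is at most $C\eta_0b^k$. For small $\eta_0$, (R1) yields \eqref{e:ind}.
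\end{proof}

\begin{proposition}\label{p:count}
There is $A=A(n,\eps,\Lambda)$ such that, if $r_0\leq\varrho\leq1/A$, every $r_0$-separated set $T\subset\cS\cap B_\varrho(x)$ has at most $C(\varrho/r_0)^k$ points.
\end{proposition}

\begin{proof}
A small $\tau=\tau(n)$ is fixed at the end. Take $\delta$ and $A_2$ from Proposition~\ref{p:rigid} with $\eta=\eta_0/2$, and put $A:=\max\{A_2,1/\eta_0\}\geq4A_1$.

For $E\in\R$, let $\mathfrak m(E)$ be the supremum of $(r_0/\varrho)^k\,\#T$ over all $x,\varrho,T$ as in the statement such that $N(\cdot,A\varrho)\leq E$ on $T$. This number is finite, since $r_0$ is fixed, and it vanishes for $E<1$. By \eqref{e:Lambda} it is enough to prove
\begin{equation}\label{e:rec}
\mathfrak m(E)\leq C+C\,\mathfrak m(E-\delta).
\end{equation}
Fix $x,\varrho,T$ admissible for $\mathfrak m(E)$.

\smallskip\noindent\textbf{1.}
For $y\in T$ and $r=2^{-j}\varrho$, $j\geq0$, put
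\[
F(y,r):=\{z\in T\cap B_r(y):N(z,\delta r)>E-\delta\}.
\]
Call $(y,r)$ \emph{good} if $\delta r\geq Ar_0$ and $F(y,r)$ is not contained in the $\tau r$-neighbourhood of any affine $(k-1)$-plane. For $k=0$ the latter condition means $F(y,r)\neq\emptyset$. If $(y,r)$ is good, we can choose successively $x_0,\dots,x_k\in F(y,r)$ as in Proposition~\ref{p:rigid}. Hence
\[
N(y,r/20)\geq E-\delta-\eta\geq E-\eta_0 .
\]

Let $r_y$ be the largest radius $2^{-j}\varrho$ for which $(y,r_y)$ is not good. If $r_y<\varrho$, then $(y,2r_y)$ is good, so $r_y\geq10r_0$ and $N(y,r_y/10)\geq E-\eta_0$.

By Vitali's lemma there is $T'\subset T$ such that the balls $B_{r_y/5}(y)$, $y\in T'$, are disjoint and the balls $B_{r_y}(y)$, $y\in T'$, cover $T$. At most $C(n)$ of them have $r_y=\varrho$. Lemma~\ref{l:pack} applies to the others, with radii $r_y/5$. Therefore
\begin{equation}\label{e:sum}
\sum_{y\in T'}r_y^k\leq C(n)\varrho^k .
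\end{equation}

\smallskip\noindent\textbf{2.}
Let $y\in T'$ and $r=r_y\geq r_0$. If $\delta r<Ar_0$, then $\#(T\cap B_r(y))\leq C_\tau$.

Otherwise $F(y,r)$ is covered by $C(n)\tau^{1-k}$ balls of radius $\tau r\geq r_0$. Each of them contains at most $\mathfrak m(E)(\tau r/r_0)^k$ points of $T$. The remaining points of $T\cap B_r(y)$ satisfy $N(\cdot,\delta r)\leq E-\delta$. They are covered by $C_\tau$ balls of radius $\delta r/A\geq r_0$, in which we count them using $\mathfrak m(E-\delta)$.

In both cases
\[
r_0^k\,\#(T\cap B_r(y))\leq r^k\big(C_\tau+C(n)\,\tau\,\mathfrak m(E)+C_\tau\,\mathfrak m(E-\delta)\big).
\]
Summing over $y\in T'$ and using \eqref{e:sum}, we get
\[
\mathfrak m(E)\leq C_\tau+C(n)\,\tau\,\mathfrak m(E)+C_\tau\,\mathfrak m(E-\delta).
\]
Choosing $\tau$ with $C(n)\tau\leq\frac12$ gives \eqref{e:rec}.
\end{proof}

We can now prove the quantitative form of Theorem~\ref{t:main}.

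\begin{theorem}\label{t:quant}
Assume \eqref{e:Lambda}. There is $C=C(n,\eps,\Lambda)$ such that, for $0\leq k\leq n-2$ and $0<r\leq\frac14$,
\[
\big|\cT_r(\cS^k_{\eps,r})\big|\leq Cr^{n-k},\qquad\big|\cT_r\big(\{x\in\overline B_1:N(x,r)\geq1+\eps\}\big)\big|\leq Cr^2 .
\]
Moreover $\cH^k(\cS^k_\eps)\leq C$, and $\cS^k_\eps$ is countably $k$-rectifiable.
\end{theorem}

\begin{proof}
The two volume bounds are trivial when $r$ is bounded away from zero. For small $r$, the first follows by applying Proposition~\ref{p:count} to a maximal $r$-separated subset of $\cS^k_{\eps,r}$. The second then follows from Lemma~\ref{l:nondeg}.

Let $\mu$ be the restriction of $\cH^k$ to $\cS^k_\eps$. Letting $r_0\downarrow0$ in Proposition~\ref{p:count} gives $\mu(B_\varrho(x))\leq C\varrho^k$ for all $x$ and all $\varrho\leq1/A$. In particular $\mu(\R^n)\leq C$, and $\cS^0_\eps$ is finite. For $k\geq1$, Proposition~\ref{p:beta}, Fubini's theorem and \eqref{e:tele} give
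\[
\int\!\!\int_0^{1/A}\beta^2_\mu(x,s)\frac{ds}s\,d\mu(x)\leq C\int\!\!\int_0^{1/A}W(y,s)\frac{ds}s\,d\mu(y)\leq C .
\]
We conclude by (R2).
\end{proof}

\subsection{Proofs of Theorems~\ref{t:main} and~\ref{t:buildings}}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We may assume $\eps<1$. Around each point of $M$, suitably dilated normal coordinates give a chart as in Section~2. Condition \eqref{e:Lambda} holds there for some $\Lambda$, because $N(\cdot,1)$ is continuous. The unit balls of countably many such charts cover $M$, and finitely many cover $K$. So it suffices to argue in $\overline B_1$.

By \eqref{e:ord}, $\Sigma_\eps(u)\cap\overline B_1\subset\{N(\cdot,r)\geq1+\eps\}$ for every $r$. Hence (i) follows from Theorem~\ref{t:quant}. By Lemma~\ref{l:nondeg}, $\Sigma_\eps(u)\cap\overline B_1\subset\cS^{n-2}_{\eps'}$. Since $\Sigma(u)=\bigcup_j\Sigma_{1/j}(u)$, we obtain (ii) and $\Sigma^{n-2}(u)=\Sigma(u)$.

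A change of chart distorts the balls $B_s(x)$ by a bounded factor, and on them it differs from a linear map by $o(1)$ in the derivative. The energy is doubling at $x$ by Lemma~\ref{l:doubling}. Thus \eqref{e:strata} does not depend on the chart.

If $x\in\Sigma^k(u)\cap\overline B_1$, the quotient in \eqref{e:strata} is bounded below for small $s$, and therefore for all $s\leq\frac14$. So $x\in\cS^k_{1/j}$ for some $j\geq2$, and (iii) follows from Theorem~\ref{t:quant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:buildings}]
We use \cite[Theorem~6.6]{BDM}. For a nonconstant harmonic map $u$ into a Euclidean building $X$, it gives the following.
\begin{itemize}
\item[(a)] There is $\eps>0$ such that $\Sigma(u)=\Sigma_\eps(u)$.
\item[(b)] If $\Ord^u(x)=1$, then $u$ maps a ball $B$ around $x$ into a subbuilding isometric to $\R^m\times Y$, where $m\geq1$ and $Y$ is a Euclidean building of dimension $\dim X-m$. There $u=(u_1,u_2)$, and both components are harmonic.
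\end{itemize}

We argue by induction on $\dim X$. If $\dim X=0$, or if $u$ is constant, then $\Sing(u)$ is empty. Otherwise $\Sigma(u)$ has the required properties by Theorem~\ref{t:main}.

Near a point of order one we use (b). If $\mathsf A$ is an apartment of $Y$, then $\R^m\times\mathsf A$ is a flat of maximal dimension in $X$, and hence an apartment \cite[\S4.6]{KL}. Therefore $\Sing(u)\cap B\subset\Sing(u_2)$, and the inductive hypothesis applies to $u_2$. Countably many such balls cover the points of order one. This proves the first statement.

If $\dim X=1$, then $Y$ is a point in (b). So $\Sing(u)\subset\Sigma(u)=\Sigma_\eps(u)$ by (a), and Theorem~\ref{t:main}(i) applies.
\end{proof}

\end{document}
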